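\documentclass{amsart}
\usepackage{times,amssymb}

\newcounter{lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[lemma]{Lemma}
\newtheorem{Proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{Example}[lemma]{Example}
\newtheorem{Remark}[lemma]{Remark}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\O{\mathcal O}
\def\Qb{\overline\Q}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cW{\mathcal W}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\be{\mathbf e}
\def\bff{\mathbf f}
\def\fd{\mathfrak d}
\def\fl{\mathfrak l}
\def\N{\mathrm N}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\MT{\mathrm{MT}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\ev{\mathrm{ev}}
\def\trdeg{\operatorname{trdeg}}
\def\M#1#2#3#4{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
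\def\SM#1#2#3#4{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[$p$-adic Gamma values and CM periods]{Algebraic independence of
$p$-adic Gamma values and periods of CM abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 11J85; secondary 11G15, 11G18, 11S80, 14F30}

\begin{abstract}
Let $A$ be an abelian variety with complex multiplication by a Galois
CM field, and let $p$ be a prime whose decomposition group contains
complex conjugation. By interpolating along a Hecke orbit in a
supersingular disc of a Shimura curve, we prove Andr\'e's $p$-adic
period conjecture for $A$. As consequences, for odd $p$, we obtain the
$p$-adic Lang--Rohrlich conjecture for every denominator dividing some
$p^j+1$, and the algebraic independence of the $p$-adic Chowla--Selberg
periods of all imaginary quadratic fields in which $p$ is inert.
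\end{abstract}

\maketitle

\begin{section}{Introduction}

Let $p$ be a prime, and fix embeddings of $\Qb$ into $\C$ and $\Qb_p$.
Let $A$ be an abelian variety over $\Qb$ with good reduction $A_0$ over
$\overline{\mathbb F}_p$, and let $H(A)$ be the dual of
$H^1_{\mathrm{dR}}(A/\Qb)$. By the comparison with crystalline
cohomology \cite{BO}, every endomorphism of $A_0$ acts on
$H(A)\otimes\Qb_p$. The entries of these endomorphisms in a basis of
$H(A)$ are \emph{$p$-adic periods} of $A$. We write $\cP(A)$ for the
field they generate over $\Qb$.

Andr\'e \cite{Andre-Betti,Andre-book} introduced these numbers for
supersingular $A_0$ and proposed an analogue of Grothendieck's period
conjecture for them. Ancona and Fr\u a\c til\u a \cite{AF} extended the
conjecture to motives with good reduction. For supersingular $A_0$, and
under a condition on ramification, it predicts that
$$
  \trdeg_\Q\cP(A)=\dim\MT(A)-1,
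$$
where $\MT(A)$ is the Mumford--Tate group. The inequality $\le$ is
known. In the other direction, the survey \cite{Ancona} lists the Kummer
motives, whose periods are $p$-adic logarithms, as the only verified
case of the general conjecture. We have not found in the literature an
abelian variety for which the predicted degree is positive and the
prediction is proved.

When $A$ has complex multiplication by an abelian field, its periods
are given by Morita's function $\Gamma_p$, by the work of Coleman
\cite{Coleman} and Ogus \cite{Ogus}. For an imaginary quadratic field
of discriminant $d$ prime to $p$, with character $\chi_d$, class number
$h_d$ and $\mu_d$ roots of unity, the relevant number is
$$
  \omega_{d,p}=\prod_{a=1}^{|d|-1}
  \Gamma_p\left(\frac a{|d|}\right)^{\chi_d(a)\mu_d/8h_d}.
$$
Yang \cite{Yang} met these numbers in conjectural $7$-adic evaluations
of hypergeometric series at CM-points of a Shimura curve. They are
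algebraic for split $p$ by the Gross--Koblitz formula \cite{GK}, and Yang
records the expectation that they are transcendental for inert $p$.

In this paper we prove Andr\'e's conjecture for every CM abelian variety
at a set of primes of positive density.

\begin{Theorem} \label{theorem: periods}
Let $K$ be a CM field, Galois over $\Q$, whose decomposition group at
$p$ contains complex conjugation. Let $A$ be isogenous to a product of
abelian varieties with complex multiplication by subfields of $K$. Then
$A_0$ is supersingular and
$$
  \trdeg_\Q\cP(A)=\dim\MT(A)-1.
$$
\end{Theorem}

For abelian $K$ this leads to the following statement, whose second part
confirms the expectation above in a strong form.

\begin{Theorem} \label{theorem: gamma}
Let $p$ be odd.
\begin{enumerate}
\item Let $N\ge3$ divide $p^j+1$ for some $j\ge1$. Then
$$
  \trdeg_\Q\Q\left(\Gamma_p\left(\frac1N\right),\ldots,
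  \Gamma_p\left(\frac{N-1}N\right)\right)=\frac{\varphi(N)}2,
$$
and $\Gamma_p(a/N)$ is transcendental whenever $N\nmid 2a$. If $N$ is a
prime power, the numbers $\Gamma_p(a/N)$ with $0<a<N/2$ and $(a,N)=1$
are algebraically independent.
\item The numbers $\omega_{d,p}$, where $d$ runs over all negative
fundamental discriminants with $\chi_d(p)=-1$, are algebraically
independent.
\end{enumerate}
\end{Theorem}

The number $\varphi(N)/2$ is the upper bound imposed by the reflection
and multiplication formulas. Thus part (1) is the $p$-adic
Lang--Rohrlich conjecture for these denominators.

Over $\C$, the period conjecture for CM elliptic curves is Chudnovsky's
theorem \cite{Chudnovsky}. The complex Lang--Rohrlich conjecture has very
recently been announced as a consequence of the preprint \cite{OpenAI};
see \cite{Wang}. We know that preprint only through references to it,
and use nothing from it. For the corresponding questions over function
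fields, see \cite{Wei} and the work cited there.

Both theorems are deduced in Section \ref{section: gamma} from the next
one, in which $K$ need not be Galois. For $A$ with an action of $K$ and
$\sigma:K\to\Qb$, let $H_\sigma(A)$ be the $\sigma$-eigenspace of $H(A)$.

\begin{Theorem} \label{theorem: main}
Let $K$ be a CM field of degree $2g\ge4$, let $\Phi$ be a CM type of $K$,
and let $\tau\in\Phi$. Let $A_1$ and $A_2$ have complex multiplication
by $K$, of types $\Phi$ and $(\Phi\setminus\{\tau\})\cup\{\bar\tau\}$.
Suppose that $f:A_{1,0}\to A_{2,0}$ is a $K$-linear isogeny between the
reductions. Choose generators $e_{i,\sigma}$ of the lines
$H_\sigma(A_i)$ and write
$$
  fe_{1,\sigma}=c_\sigma e_{2,\sigma},\qquad c_\sigma\in\Qb_p^\times.
$$
Then the $g$ numbers $c_\sigma$, $\sigma\in\Phi$, are algebraically
independent over $\Q$.
\end{Theorem}

The isogeny $f$ exists whenever the prime of $K$ induced by
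$\tau:K\to\Qb_p$ is stable under complex conjugation. Indeed, the
Shimura--Taniyama formula then shows that the two reductions have the
same Frobenius element in $K$ over a large finite field, and Tate's
theorem \cite{Tate} applies.

The idea of the proof is as follows. The product $A_1\times A_2$ is a
point of a unitary Shimura curve. Endomorphisms of its reduction of
size $Q$ give about $Q^{4g}$ algebraic points in one small $p$-adic
disc, each of degree at most about $Q^{2g}$. At all of them, one
horizontal frame takes values that are linear in the $c_\sigma$. The
monodromy group has dimension $3g$, and this lets us interpolate at
these points and their conjugates with polynomials of degree about $Q^2$
in the $c_\sigma$. The product formula then forces the monomials of that
degree to span a space of dimension at least about
$Q^{4g}/Q^{2g}=(Q^2)^g$. A single algebraic relation would make the
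dimension $O((Q^2)^{g-1})$.

Several ingredients have earlier sources. Interpolation determinants are
due to Laurent \cite{Laurent}. Isogenous points were used for
transcendence in the proof of the Mahler--Manin conjecture \cite{BDGP}.
The action of the endomorphisms of the special fibre on a supersingular
disc and on its horizontal sections is classical; see
\cite{GH,Andre-book}. The Wronskian argument in Section
\ref{section: interpolation} follows the pattern of Shidlovskii's lemma,
as in \cite{BB}.

\begin{Remark}
We do not prove the conjecture of \cite{AF} for CM abelian varieties at
the remaining primes, nor for abelian varieties without complex
multiplication. At a general prime, the Shimura curve would have to be
replaced by a surface, and the count above no longer gives a
contradiction.
\end{Remark}

\begin{Remark}
Theorem \ref{theorem: gamma} involves only fields unramified at $p$, but
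the proofs of Theorems \ref{theorem: periods} and \ref{theorem: main}
need no such assumption. This disagrees with a ramified example stated
in \cite{Andre-book,AF}. We examine that case in Example
\ref{example: ramified}.
\end{Remark}
\end{section}

\begin{section}{Realization of $p$-adic Gamma values as periods}
\label{section: gamma}

In this section we assume Theorem \ref{theorem: main} and deduce the
other two theorems. We compute in the group $\Qb_p^\times/\Qb^\times$,
which is a $\Q$-vector space. Algebraic independence makes sense for its
elements.

Let $A$ have CM type $(K,\Phi)$. For $\sigma:K\to\Qb$, define a function
on $\Gal(\Qb/\Q)$ by
$$
  \chi_{A,\sigma}(\rho)=\begin{cases}
  1/2,&\text{if }\rho\sigma\in\Phi,\\ -1/2,&\text{otherwise}.\end{cases}
$$
Let $\cX$ be the $\Q$-span of all these functions. For a Galois CM field
$K\subset\Qb$, let $\cX_K\subset\cX$ be the space of odd $\Q$-valued
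functions on $\Gal(K/\Q)$. It has dimension $[K:\Q]/2$.

Let $w\in\Gal(\Qb_p/\Q_p)$ have degree $m\ge0$, meaning that it induces
$x\mapsto x^{p^m}$ on $\overline{\mathbb F}_p$. The reduction of the
conjugate $A^w$ is $A_0^{(p^m)}$, so the relative Frobenius gives a
linear map
$$
  F_w:H(A)\otimes\Qb_p\longrightarrow H(A^w)\otimes\Qb_p.
$$
It commutes with $K$. Let $\beta_w(A,\sigma)\in\Qb_p^\times/\Qb^\times$
be its coefficient with respect to generators of $H_\sigma(A)$ and
$H_\sigma(A^w)$.

\begin{theorem}[Deligne \cite{Deligne}, Blasius \cite{Blasius}]
\label{theorem: Blasius}
Let $A$ be an abelian variety over $\Qb$ with good reduction. The
$\C$-span of the Hodge classes in
$H_1(A(\C),\C)^{\otimes2r}=H(A)^{\otimes2r}\otimes\C$ is spanned by
elements $t\in H(A)^{\otimes2r}$ that satisfy $F_wt=p^{rm}t^w$.
\end{theorem}

The following consequence is known; compare \cite[Proposition
2.1]{Kashio}.

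\begin{Lemma} \label{lemma: linear}
There is a $\Q$-linear map $\beta_w:\cX\to\Qb_p^\times/\Qb^\times$ with
$\beta_w(\chi_{A,\sigma})=\beta_w(A,\sigma)$.
\end{Lemma}

\begin{proof}
Suppose that $\sum_i\chi_{A_i,\sigma_i}=0$. The number of terms is even,
say $2r$. Every conjugate $\bigotimes_iH_{\rho\sigma_i}(A_i)$ of the
line $\bigotimes_iH_{\sigma_i}(A_i)$ has Hodge type $(-r,-r)$, so this
line lies in the span of the Hodge classes of $\prod_iA_i$. By Theorem
\ref{theorem: Blasius}, $F_w$ sends an algebraic generator of it to an
algebraic vector. Hence $\prod_i\beta_w(A_i,\sigma_i)=1$. As
$\chi_{A,\bar\sigma}=-\chi_{A,\sigma}$, relations of this shape generate
all linear relations.
\end{proof}

\begin{Lemma} \label{lemma: entries}
Let $K$ be a Galois CM field on which $w$ acts as complex conjugation,
and let $A$ and $A'$ have complex multiplication by $K$. Then $A_0$ and
$A_0'$ are supersingular. If the component
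$H_\sigma(A)\to H_{\sigma'}(A')$ of a homomorphism $A_0\to A'_0$ has
coefficient $c\ne0$, then
$$
  c^2=\beta_w(\chi_{A,\sigma}-\chi_{A',\sigma'}).
$$
Moreover, $\beta_w(A,\sigma)$ is represented by an element of $\cP(A)$.
\end{Lemma}

\begin{proof}
Complex conjugation is central in $\Gal(K/\Q)$, so it fixes every prime
above $p$. By the Shimura--Taniyama formula, all slopes are $1/2$. The
reductions are therefore isogenous to powers of a supersingular elliptic
curve, and $\Hom(A_0,A_0')\otimes\Qb$ is a $\Qb$-structure on
$\Hom(H(A),H(A'))\otimes\Qb_p$. This structure is stable under the
projections to the eigenlines $L=H_\sigma(A)$ and $L'=H_{\sigma'}(A')$.
Hence all nonzero coefficients from $L$ to $L'$ have the same class
$c(L,L')$.

Write $\bar L=H_{\bar\sigma}(A)$. Composing maps, and taking adjoints
for polarizations defined over $\Qb$, we get
$$
  c(L,L'')=c(L,L')c(L',L''),\qquad c(L,L')=c(\bar L',\bar L).
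$$
It follows that $c(L,\bar L)=c(L,L')^2c(L',\bar L')$. Finally, $A^w$ has
type $w\Phi=\overline\Phi$, so there is a conjugate-linear isogeny
$A^w\to A$ over $\Qb$. Composing it with $F_w$ gives an endomorphism of
$A_0$ and shows that $\beta_w(A,\sigma)=c(L,\bar L)$.
\end{proof}

\begin{Proposition} \label{proposition: beta}
For $K$ and $w$ as in Lemma \ref{lemma: entries}, the map $\beta_w$
sends linearly independent elements of $\cX_K$ to algebraically
independent numbers.
\end{Proposition}

\begin{proof}
After adjoining a real quadratic field in which $p$ splits, we may
assume that $[K:\Q]\ge4$. Take $A_1$, $A_2$ and $f$ as in Theorem
\ref{theorem: main}, with $\tau$ the identity. The function
$\chi_{A_1,\sigma}-\chi_{A_2,\sigma}$ is $1$ at $\sigma^{-1}$, is $-1$ at
$\bar\sigma^{-1}$, and vanishes elsewhere. For $\sigma\in\Phi$, these
functions form a basis of $\cX_K$. By Lemma \ref{lemma: entries} their
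images are the $c_\sigma^2$, which are algebraically independent. The
images of any two bases generate fields with the same algebraic closure,
and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: periods}]
Choose $w$ acting on $K$ as complex conjugation. Neither $\cP(A)$ nor
$\dim\MT(A)$ changes under isogeny, or when a factor is replaced by a
power. So we may assume that $A=\prod_iA_i$, where each $A_i$ has
complex multiplication by $K$. By Lemma \ref{lemma: entries}, $\cP(A)$
contains the $\beta_w(A_i,\sigma)$ and is algebraic over the field they
generate. By Proposition \ref{proposition: beta}, its transcendence
degree is the dimension of the span of the $\chi_{A_i,\sigma}$. The
character group of $\MT(A)$ is the group generated by the functions
$\chi_{A_i,\sigma}+1/2$, and it contains the constant $1$. Its rank is
therefore one more than that dimension.
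\end{proof}

Now let $p$ be odd and let $w$ have degree $1$. Let $u$ be the
cyclotomic character. For nonzero $x\in\Z_{(p)}/\Z$, put
$b_x(\rho)=\{u(\rho)x\}-1/2$, where the braces denote the fractional
part, and put $b_0=0$. The class of $\Gamma_p(x)$ depends only on $x$
modulo $\Z$.

The Jacobian of the Fermat curve of degree $N$ is isogenous to a product
of CM abelian varieties. Its eigenlines $L_{r,s}$ are indexed by the
pairs $r,s\in\frac1N\Z/\Z$ with $r$, $s$ and $r+s$ nonzero. The function
attached to $L_{r,s}$ is $b_{r+s}-b_r-b_s$.

\begin{theorem}[{\cite[Theorem 1.7]{Coleman}; see also \cite[Theorem
2.4(i)]{Kashio}}] \label{theorem: Coleman}
If $p\nmid 2N$, then $F_w$ maps $L_{r,s}$ to $L_{r/p,s/p}$, with
coefficient $\Gamma_p(r+s)/\Gamma_p(r)\Gamma_p(s)$ modulo $\Qb^\times$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem: gamma}]
Let $\cY$ be the span of the $b_x$, and put
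$(\Pi b)(\rho)=b(w^{-1}\rho)$, so that $\Pi b_x=b_{x/p}$. If $x$ has
order $N\ge3$, then
$$
  \sum_{i=1}^{N-2}(b_x+b_{ix}-b_{(i+1)x})=Nb_x.
$$
Theorem \ref{theorem: Coleman} and the reflection formula now give
$\beta_w(b_x)=\Gamma_p(x)$. This also holds when $2x=0$, as both sides
are then trivial. On a Fermat Jacobian, $F_{w^j}=F_w^j$. Hence
$\beta_{w^j}=\beta_w\circ(1+\Pi+\cdots+\Pi^{j-1})$ on $\cY$.

Let $K$ be an imaginary abelian field on which $w^j$ acts as complex
conjugation. Then $\Pi^j=-1$ on $\cX_K$. So $1-\Pi$ is injective there,
and
$$
  \beta_w(b)^2=\beta_{w^j}((1-\Pi)b),\qquad b\in\cY\cap\cX_K.
$$
By Proposition \ref{proposition: beta}, $\beta_w$ sends linearly
independent elements of $\cY\cap\cX_K$ to algebraically independent
numbers.

For an odd primitive Dirichlet character $\psi$ of conductor $m$ prime
to $p$, we have
\begin{equation} \label{equation: Bernoulli}
  \sum_{a\bmod m}\psi(a)b_{a/m}=B_{1,\psi}\,\psi^{-1},\qquad
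  B_{1,\psi}=-L(0,\psi)\ne0.
\end{equation}
For (1), take $K=\Q(\mu_N)$. By \eqref{equation: Bernoulli}, the
$b_{a/N}$ span $\cX_K$. Also $b_{a/N}\ne0$ if $N\nmid2a$. If $N$ is a
prime power, the sum in \eqref{equation: Bernoulli} is unchanged when
$m$ is replaced by $N$, so the $b_{a/N}$ with $0<a<N/2$ and $(a,N)=1$
form a basis.

For (2), let $K$ be the compositum of finitely many of the fields
$\Q(\sqrt d)$, and take $j=1$. By \eqref{equation: Bernoulli},
$\omega_{d,p}$ is the image under $\beta_w$ of a nonzero rational
multiple of $\chi_d$. Distinct characters are linearly independent.
\end{proof}
\end{section}

\begin{section}{Realization of periods on a Shimura curve}
\label{section: curve}

We keep the notation of Theorem \ref{theorem: main}, and let $K^+$ be
the maximal real subfield of $K$. Replacing the $A_i$ by isogenous
varieties, or $f$ by a multiple, changes the $c_\sigma$ by algebraic
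factors. So we may assume that $\O_K$ acts on $A_1$ and $A_2$. Choose
polarizations whose Rosati involutions induce complex conjugation on
$K$. We may assume that the adjoint $f^\dagger$ is an isogeny. Then
$f^\dagger f$ and $ff^\dagger$ are multiplication by the same totally
positive $\nu\in\O_{K^+}$. Put $A=A_1\times A_2$, with the product
polarization $\lambda$.

Let $\ell=\ell_1\ell_2$ be a product of two distinct odd primes other
than $p$, and give $A$ a full level $\ell$ structure. Let $\cM$ be the
fine moduli scheme over $\Z[1/\ell]$ of abelian schemes of dimension $2g$
with an action of $\O_K$, a compatible polarization of degree
$\deg\lambda$, and a full level $\ell$ structure. It is quasi-projective,
being finite over Mumford's moduli scheme \cite{Mumford}. We shall not
need it to be smooth at $p$.

Let $E\subset\Qb$ be a number field containing all conjugates of $K$,
over which $A$, its structures and the $e_{i,\sigma}$ are defined, and
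over which $A$ has good reduction everywhere. Let $v$ be its place given
by $\Qb\subset\Qb_p$, and let $\O_v$ be the ring of integers of $E_v$.
We assume that $f$ is defined over the residue field, so that
$c_\sigma\in E_v$.

Let $X\subset\cM_E$ be the open and closed locus where $K$ acts on the
Lie algebra as it does for $A$, and let $x_0\in X(E)$ be the point $A$.
By \cite{Shimura}, each complex component of $X$ is the quotient of the
unit disc by a torsion-free arithmetic subgroup of the unitary group of
a hermitian plane over $K$. This plane has signature $(1,1)$ at $\tau$
and is definite at the other places. As $g\ge2$, $X$ is a smooth
projective curve. We enlarge $E$ so that its components are
geometrically connected.

For $\sigma\in\Phi$, let $\cH_\sigma$ be the $\sigma$-part of the
relative de Rham homology. It is a bundle of rank $2$ on $X$, with the
Gauss--Manin connection. By Borel's density theorem, on each component
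the joint monodromy of these $g$ bundles has Zariski dense image in
$\PGL_2(\C)^g$.

A \emph{frame} at a point of $X$ is a choice of basis in each of the $g$
fibres. The group $\GL_2^g$ acts on frames on the right. Let $\be$ be
the frame $(e_{1,\sigma},e_{2,\sigma})_{\sigma\in\Phi}$ at $x_0$. For
$\theta=(\theta_\sigma)_{\sigma\in\Phi}$, put
$$
  \delta(\theta)=\left(\M100{\theta_\sigma}\right)_{\sigma\in\Phi}.
$$
With $c=(c_\sigma)$, the frame $\be\delta(c)$ is
$(e_{1,\sigma},fe_{1,\sigma})_\sigma$.

Fix a dense affine open subset $X^\circ$ containing $x_0$, with
trivializations of the $\cH_\sigma$ and a nowhere vanishing vector field
$\partial$. The frame bundle over $X^\circ$ is then the affine variety
$X^\circ\times\GL_2^g$. We also write $\partial$ for the horizontal lift
of the vector field to it.

Take a local parameter $t$ at $x_0$. The coordinates on an affine
neighbourhood of the section $x_0$ in $\cM_{\O_v}$ are convergent power
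series in $t$ with integral constant terms. After rescaling $t$, they
lie in the Tate algebra $\O_v\langle t\rangle$ and are constant modulo
$p^2$, and the disc $|t|\le1$ lies in $X^\circ$. So the universal family
over $\O_v\langle t\rangle$ is constant modulo $p^2$. By the crystalline
nature of de Rham cohomology \cite{BO}, the frame $\be\delta(c)$ extends
to a horizontal frame $\bff$ with coefficients in $E_v\langle t\rangle$.
Moreover, parallel transport from $x_0$ to a point $t\in\O_v$ is the map
induced by the isomorphism modulo $p^2$ between the two fibres.

Choose $m\ge2$ such that every point of $X(E_v)\cap\cM(\O_v)$ congruent
to $x_0$ modulo $p^m$ lies in the smaller disc $|t|\le|p|$. Some nonzero
multiples of $f$ and $f^\dagger$ lift to $\O_v/p^m$, by \cite[Lemma
1.1.3]{Katz}. Fix a positive integer $M$, divisible by $p$, $\ell$, $\nu$
and the discriminant of $K$, such that $Mf$ and $Mf^\dagger$ lift.

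For a large integer $Q$, let $S(Q)$ be the set of pairs
$\alpha=(a,b)\in\O_K^2$ such that
$$
  a\equiv1,\quad b\equiv0\pmod M,\qquad (a\bar a,b\bar b)=1,
$$
and
$$
  |\sigma(a)-Q|\le Q/20,\qquad |\sigma(b)-Q|\le Q/20
  \qquad(\sigma\in\Phi).
$$
We identify $\alpha$ with an endomorphism of $A$ modulo $p^m$, and attach
to it a number and an element of $\GL_2(E)^g$:
$$
  \alpha=\M a{-\bar bf^\dagger}{bf}{\bar a},\qquad
  n(\alpha)=a\bar a+\nu b\bar b,\qquad
  \gamma_\alpha=\left(\sigma\M{\bar a}{\nu\bar b}{-b}a\right)_{\sigma\in\Phi}.
$$
We have $\alpha^\dagger\alpha=n(\alpha)$, and $n=n(\alpha)$ is prime to
$abM$. In the frame $\be\delta(c)$, the matrix of $\alpha^{-1}$ is
$\gamma_\alpha$, up to the scalar $\sigma(n)$ in each factor.

The kernel of $\alpha$ is \'etale. It lifts uniquely to a subgroup
$C_\alpha\subset A[n]$, which is the graph of the isomorphism
$-\bar a^{-1}bf:A_1[n]\to A_2[n]$. Since $\alpha^*\lambda=\lambda n$, the
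polarization $\lambda n$ descends to a polarization of $A/C_\alpha$ of
degree $\deg\lambda$.

Let $\Sigma_n$ be the set of all conjugates over $E$ of the groups
$C_\alpha$ with $\alpha\in S(Q)$ and $n(\alpha)=n$. For $C\in\Sigma_n$,
let $\phi_C:A\to A/C$ be the projection. With the descended polarization
and the level structure carried over by $\phi_C$, the variety $A/C$ is a
point $x_C\in X(\Qb)$. It has the frame $\be_C=\phi_C\be$. Both $x_C$ and
$\be_C$ depend on $C$ equivariantly under $\Gal(\Qb/E)$.

From now on $\epsilon>0$ is fixed. Implied constants may depend on
everything except $Q$.

\begin{Lemma} \label{lemma: leaf}
Let $\alpha\in S(Q)$ and $C=C_\alpha$. Then $x_C$ lies in the disc
$|t|\le|p|$, and
$$
  \bff(x_C)=\be_C\,\delta(c)\,\gamma_\alpha
$$
up to a scalar in each factor.
\end{Lemma}

\begin{proof}
Modulo $p^m$, we have $\alpha=\iota\phi_C$ for an isomorphism
$\iota:A/C\to A$. It respects the action of $\O_K$ and the
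polarizations. It also respects the level structures, since $\alpha$ is
the identity on $A[\ell]$. Hence $x_C\equiv x_0\pmod{p^m}$, and parallel
transport from $x_0$ to $x_C$ is $\iota^{-1}=\phi_C\alpha^{-1}$. Apply
this map to $\be\delta(c)$.
\end{proof}

\begin{Lemma} \label{lemma: points}
There are $O(Q^{2g})$ values of $n$, and $|\Sigma_n|\ll Q^{2g+\epsilon}$
for each. The point $x_C$ determines $n$ and $C$. For large $Q$, all
the points $x_C$ lie in $X^\circ$.
\end{Lemma}

\begin{proof}
The conjugates of $n\in\O_{K^+}$ are $O(Q^2)$, which gives the first
claim. An element of $\Gal(\Qb/E)$ acts on $A_i[n]$ by some
$u_i\in(\O_K/n)^\times$. By the Weil pairing, $u_1\bar u_1$ and
$u_2\bar u_2$ are both the value of the cyclotomic character. Hence every
$C\in\Sigma_n$ is the graph of $uf$ for some $u\in(\O_K/n)^\times$ with
$\nu u\bar u=-1$. As $n$ is prime to the discriminant of $K$, the number
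of such $u$ is at most
$$
  \N_{K^+/\Q}(n)\prod_{\fl\mid n}(1+\N\fl^{-1})\ll Q^{2g+\epsilon},
$$
where $\fl$ runs over primes of $K^+$.

Suppose that $C\in\Sigma_n$, $C'\in\Sigma_{n'}$, and that
$\iota:A/C\to A/C'$ preserves all structures. The two CM types differ,
so $\phi_{C'}^{-1}\iota\phi_C$ is an element $(u_1,u_2)$ of $K\times K$.
As $C$ and $C'$ are graphs of isomorphisms, $\phi_C$ and $\phi_{C'}$
embed each $A_i$. Therefore $u_i\in\O_K^\times$. The polarizations give
$n/n'=u_i\bar u_i$. By the definition of $S(Q)$, all conjugates of the
algebraic integer $n/n'-1$ have absolute value less than $1$. So $n=n'$,
and the $u_i$ are roots of unity. The level structures give
$u_i\equiv1\pmod\ell$. Thus $u_i=1$ and $C=C'$.

Finally, the subvarieties $\phi_C(A_1)$ and $\phi_C(A_2)$ depend only on
$x_C$, and their intersection has order $\N_{K/\Q}(n)\asymp Q^{4g}$. So a
given point of the finite set $X\setminus X^\circ$ occurs only for
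bounded $Q$.
\end{proof}

\begin{Lemma} \label{lemma: height}
The points $(x_C,\be_C)$ have absolute logarithmic height $O(\log Q)$ in
any fixed affine embedding of $X^\circ\times\GL_2^g$.
\end{Lemma}

\begin{proof}
Normalize in $X$ the moduli schemes of levels $\ell_1$ and $\ell_2$, and
glue the results. This gives a model of $X$ of finite type over $\O_E$
to which the universal abelian scheme extends. Each $x_C$ is an integral
point of it, since $A/C$ has good reduction everywhere. We norm the
fibres of $\cH_\sigma$ by the integral de Rham homology at finite
places, and by the Hodge metric of the polarization at infinite places.

By \cite[Lemma 5]{Faltings}, the Faltings height of $A/C$ exceeds that
of $A$ by at most $\frac12\log|C|=O(\log Q)$. On integral points this
height is a Weil height for the Hodge line bundle, which is ample on
$X$. Hence the affine coordinates $y_1,y_2,\ldots$ of $X^\circ$ have
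height $O(\log Q)$ at $x_C$.

Let $s$ be a section of $\cH_\sigma^\vee$ over $X^\circ$. At an integral
point $x$ lying in $X^\circ$, and at any place $v'$, we have
$$
  \log\|s(x)\|_{v'}\le O(1)\log^+\max_i|y_i(x)|_{v'}+a_{v'}.
$$
Here $a_{v'}$ depends only on the place of $E$ below $v'$, and vanishes
for all but finitely many of those. At infinite places this holds
because $X(\C)$ is compact. At finite places, cover the model by finitely
many affine open sets on which the de Rham bundle is free. On each of
them, the coefficients of $s$ are fixed polynomials over $E$ in the
$y_i$ and in integral coordinates.

The map $\phi_C$ has norm at most $1$ at finite places. It has norm
$O(Q)$ at infinite places, because it pulls the polarization back to
$\lambda n$. Taking for $s$ the duals of the trivializing sections, we
see that the entries of $\be_C$ have height $O(\log Q)$. The same then
holds for the inverses of its determinants.
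\end{proof}

Call a finite family in $\GL_2(\C)^g$ \emph{$\kappa$-separated} if, for
each member, there is a polynomial in the $g$ bottom rows, homogeneous
of degree $2\kappa$ in each row, which is nonzero at that member and
vanishes at all the others.

\begin{Lemma} \label{lemma: separated}
Let $\kappa=\lceil Q^{2+\epsilon}\rceil$. For large $Q$, there is a
subset $S\subset S(Q)$ with $|S|\gg Q^{4g-\epsilon}$ such that, for each
$n$, the $\gamma_\alpha$ with $\alpha\in S$ and $n(\alpha)=n$ form a
$\kappa$-separated family.
\end{Lemma}

\begin{proof}
Write $\|z\|=\max_\sigma|\sigma(z)|$ for $z\in K$. A nonzero element of a
fractional ideal $\fd$ has $\|z\|\ge\N\fd^{1/2g}$. By packing,
\begin{equation} \label{equation: packing}
  \#\{z\in\fd:0<\|z\|\le R\}\ll R^{2g}/\N\fd
\end{equation}
uniformly in $R$ and $\fd$. In particular, the number of pairs $(a,b)$ in
our region for which a prime $\fl$ of $K$ divides both $a$ and $b\bar b$
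is $O(Q^{4g}/\N\fl^2)$. The usual sieve for coprime pairs therefore gives
$|S(Q)|\asymp Q^{4g}$.

For distinct $(a,b),(a',b')\in S(Q)$ with the same value of $n$, put
$$
  y=\bar aa'+\nu\bar bb',\qquad z=ab'-a'b.
$$
Then
\begin{equation} \label{equation: quaternion}
  y\bar y+\nu z\bar z=n^2,\qquad na'=ay-\nu\bar bz,\qquad nb'=by+\bar az.
\end{equation}
We have $z\ne0$. Otherwise $(a',b')=u(a,b)$ with $u\in\O_K$, as $a$ and
$b$ are coprime, and $\|u-1\|<1$ would force $u=1$. Call the two pairs
\emph{close} if $\|z\|\le Q$. We claim that this happens
$O(Q^{4g+\epsilon})$ times.

Fix $n$ and $z$. By the divisor bound, the first equation in
\eqref{equation: quaternion} leaves $O(Q^{\epsilon/2})$ choices of $y$.
Fix $y$ too. The other two equations show that $(a,b)$ determines
$(a',b')$, and that $by+\bar az\equiv0\pmod n$. Let $(a_1,b_1)$ be one
solution and let $\fd=n\O_K+z\O_K$. Every solution satisfies
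$z(\bar a_1b-\bar ab_1)\equiv0\pmod n$, that is,
$$
  \bar a_1b-\bar ab_1\in n\fd^{-1}.
$$
This element has size $O(Q^2)$, so by \eqref{equation: packing} it takes
$O(\N\fd)$ values. Its value determines $(\bar a,b)$ up to adding
$u(\bar a_1,b_1)$ with $u\in\O_K$, and the size conditions force
$\|u\|<1$, so $u=0$. Using \eqref{equation: packing} once more, we
bound the number of close pairs by a constant times
$$
  Q^{\epsilon/2}\sum_n\sum_{\fd\mid n}\N\fd\cdot\frac{Q^{2g}}{\N\fd}
  \ll Q^{4g+\epsilon}.
$$

By Tur\'an's theorem, there is a set $S\subset S(Q)$ with
$|S|\gg Q^{4g-\epsilon}$ that contains no close pair. For $\alpha\in S$,
let $r_{\alpha,\sigma}\in\C^2$ be the unit vector in the direction of
$(-\sigma(b),\sigma(a))$, and put
$r_\alpha=\bigotimes_\sigma r_{\alpha,\sigma}^{\otimes2\kappa}$. If
$\alpha\ne\alpha'$ have the same $n$, then $|\sigma(z)|>Q$ for some
$\sigma$. For this $\sigma$,
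$$
  1-|\langle r_{\alpha,\sigma},r_{\alpha',\sigma}\rangle|^2
  =|\det(r_{\alpha,\sigma},r_{\alpha',\sigma})|^2\ge\frac1{5Q^2}.
$$
So $|\langle r_\alpha,r_{\alpha'}\rangle|\le\exp(-Q^\epsilon/5)$. For
large $Q$, the Gram matrix of the $r_\alpha$ with a given $n$ is
strictly diagonally dominant. These vectors are therefore linearly
independent, and linear forms dual to them give the required
polynomials.
\end{proof}
\end{section}

\begin{section}{Interpolation by sections of flat bundles}
\label{section: interpolation}

Here we solve an interpolation problem in which the periods are replaced
by indeterminates $\theta=(\theta_1,\ldots,\theta_g)$. The point is to
keep the degree in $\theta$ small. In this section $X$ is a connected
smooth projective complex curve of genus $g_X$. It carries $g$ bundles
of rank $2$ with connection, whose joint monodromy is Zariski dense in
$\PGL_2(\C)^g$.

Let $U_k$ be the space of functions of $Y\in\GL_2(\C)^g$ spanned by the
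products
$$
  \prod_{i=1}^g\frac{u_i(Y_i)}{(\det Y_i)^k},
$$
where $u_i$ is a monomial of degree $2k$ in the entries of $Y_i$. These
functions are invariant under scalars, $U_k\subset U_{k+1}$, and
$U_kU_l\subset U_{k+l}$. Let $R_j$ be the space of Laurent polynomials in
$\theta$ with all exponents in $[-j,j]$.

Fix $\kappa\ge1$, and put $k=3\kappa$ and $V_j=U_k\otimes R_j$. Let
$\cE_j$ be the flat bundle whose fibre at $x$ consists of the functions
$F$ of a frame at $x$ and of $\theta$ such that $F(\be Y;\theta)\in V_j$
for one, hence every, frame $\be$ at $x$. A local horizontal frame
identifies $\cE_j$ with the constant bundle $V_j$, and monodromy acts by
left translation on $Y$.

Let $\cB\subset\GL_2(\C)^g$ be the set of the $\kappa^{2g}$ elements
whose components are of the form $\SM{h_1}{h_2}01$, with integers
$1\le h_1\le\kappa$ and $0\le h_2<\kappa$.

\begin{Lemma} \label{lemma: fibre}
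Let $S$ be a $\kappa$-separated family, and let $r_{h,\gamma}\in R_j$ be
given for $h\in\cB$ and $\gamma\in S$. Then there is $F\in V_{j+k}$ with
$F(h\delta(\theta)\gamma;\theta)=r_{h,\gamma}$ for all $h$ and $\gamma$.
\end{Lemma}

\begin{proof}
It suffices to find $F\in V_k$ whose value is a nonzero constant at a
given pair $(h_0,\gamma_0)$ and is zero at all other pairs. Let $\Psi$ be
a polynomial separating $\gamma_0$ from the rest of $S$. The bottom rows
of $h\delta(\theta)\gamma$ are those of $\gamma$, multiplied by the
$\theta_i$. So the function
$$
  \Psi(Y)\prod_i(\theta_i\det Y_i)^{-\kappa}\in U_\kappa\otimes R_\kappa
$$
vanishes at $h\delta(\theta)\gamma$ if $\gamma\ne\gamma_0$, and is a
nonzero constant there if $\gamma=\gamma_0$.

Now put $Z=Y\gamma_0^{-1}\delta(\theta)^{-1}$. In each factor, the
functions $Z_{11}^2/\det Z$ and $Z_{11}Z_{12}/\det Z$ belong to
$U_1\otimes R_1$. At $Y=h\delta(\theta)\gamma_0$ they take the values
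$h_1$ and $h_2$. Multiply the function above by Lagrange polynomials of
degree $\kappa-1$ in each of these, chosen to single out $h_0$.
\end{proof}

\begin{Proposition} \label{proposition: interpolation}
Let $\Sigma\subset X$ be finite and nonempty, and let
$\infty\in X\setminus\Sigma$. For each $x\in\Sigma$, choose a local
parameter $t$, a local horizontal frame $\be_x(t)$, and a
$\kappa$-separated family $S_x$. Let $q$, $T$ and $D$ be positive
integers, put $J=(2q+1)k$ and $r=\dim V_J$, and suppose that
$$
  (\kappa^{2g}/|\Sigma|)^q>r,\qquad D\ge T+r+g_X(r+1).
$$
Then for any complex numbers $a_{x,\gamma,s}$ there is
$F\in H^0(X,\cE_J(D\infty))$ such that
$$
  F(\be_x(t)\delta(\theta)\gamma;\theta)\equiv
  \sum_{s=0}^{T-1}a_{x,\gamma,s}t^s\pmod{t^T}
$$
identically in $\theta$, for all $x\in\Sigma$ and $\gamma\in S_x$.
\end{Proposition}

\begin{proof}
Near $x$, trivialize $\cE_J$ by $\be_x(t)$ and write
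$F=\sum_sF_{x,s}t^s$ with $F_{x,s}\in V_J$. Define
$$
  \ev_x:V_J\to R_{J+k}^{S_x},\qquad
  G\mapsto\bigl(G(\delta(\theta)\gamma;\theta)\bigr)_{\gamma\in S_x}.
$$
This map sends $V_j$ into $R_{j+k}^{S_x}$. Suppose that the proposition
fails. Then there are linear forms $\Lambda_{x,s}$ on $R_{J+k}^{S_x}$,
not all vanishing on the constants $\C^{S_x}$, such that
$$
  \sum_{x\in\Sigma}\sum_{s<T}\Lambda_{x,s}(\ev_xF_{x,s})=0
  \qquad\text{for all }F\in H^0(X,\cE_J(D\infty)).
$$
By Serre duality, there is a meromorphic section $u$ of
$\cE_J^\vee\otimes\Omega_X^1$ that is holomorphic outside $\Sigma$,
vanishes to order at least $D$ at $\infty$, and has polar part
$$
  \sum_{s<T}(\Lambda_{x,s}\circ\ev_x)\,t^{-s-1}dt
$$
at each $x\in\Sigma$.

For $k\le j\le J$, let $u_j$ be the restriction of $u$ to $\cE_j$. It is
nonzero, since $\ev_x(V_k)$ contains the constants by Lemma
\ref{lemma: fibre}. In a horizontal trivialization, take the span of the
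Laurent coefficients of $u_j$ at a point. By analytic continuation, these
spans form a flat subbundle $\cW_j\subset\cE_j^\vee$. Let $w_j$ be its
rank, so that $1\le w_j\le r$. Let $d_{x,j}$ be the dimension of the
span of the polar coefficients of $u_j$ at $x$. We prove two
inequalities.

The first is
\begin{equation} \label{equation: Wronskian}
  w_j\le\sum_{x\in\Sigma}d_{x,j}.
\end{equation}
Write $w=w_j$ and, locally, $u_j=\sum_if_ib_i\,dt$, where
$b_1,\ldots,b_w$ is a horizontal basis of $\cW_j$. The $f_i$ are linearly
independent over $\C$. Their Wronskian, multiplied by
$b_1\wedge\cdots\wedge b_w\,(dt)^{w(w+1)/2}$, is independent of the basis
and of $t$. It is thus a nonzero meromorphic section of
$\det\cW_j\otimes(\Omega^1_X)^{\otimes w(w+1)/2}$. As $\cW_j$ is flat,
this line bundle has degree $(g_X-1)w(w+1)$. The section vanishes to
order at least $wD$ at $\infty$. At $x\in\Sigma$, we can choose the basis
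so that only $d_{x,j}$ of the $f_i$ have a pole. The Wronskian then has a
pole of order at most $(T+w)d_{x,j}$. Hence
$$
  (T+w)\sum_xd_{x,j}\ge wD-(g_X-1)w(w+1)\ge w(T+r),
$$
which gives \eqref{equation: Wronskian}.

The second is
\begin{equation} \label{equation: growth}
  w_{j+2k}\ge\kappa^{2g}d_{x,j}\qquad(x\in\Sigma,\ k\le j\le J-2k).
\end{equation}
The fibre of $\cW_{j+2k}$ at $x$ is stable under monodromy, and so under
all left translations. It therefore contains the linear forms
$$
  G\mapsto\Lambda_{x,s}\Bigl(
  \bigl(G(h\delta(\theta)\gamma;\theta)\bigr)_{\gamma\in S_x}\Bigr),
  \qquad h\in\cB,\ s<T.
$$
By Lemma \ref{lemma: fibre}, as $G$ runs over $V_{j+2k}$, the arguments
for the different $h$ can be prescribed independently in
$R_{j+k}^{S_x}\supset\ev_x(V_j)$. So these forms span a space of
dimension at least $|\cB|\,d_{x,j}$. This is \eqref{equation: growth}.

The two inequalities give $w_{j+2k}\ge(\kappa^{2g}/|\Sigma|)w_j$.
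Applying this $q$ times, starting from $j=k$, we obtain $w_J>r$, which
is impossible.
\end{proof}
\end{section}

\begin{section}{Proof of Theorem \ref{theorem: main}}

We return to the notation of Section \ref{section: curve}. Suppose that
$P(c)=0$ for some nonzero $P\in\Z[\theta]$. Put
$$
  \epsilon=\frac1{g+1},\qquad q=11g(g+1),
$$
and, for a large integer $Q$,
$$
  \kappa=\lceil Q^{2+\epsilon}\rceil,\quad k=3\kappa,\quad J=(2q+1)k,
  \quad T=Q^{11g},\quad D=2T.
$$
Let $S$ be the set from Lemma \ref{lemma: separated}. Define
$$
  \Omega=\{(C,\alpha,s):\alpha\in S,\ C\in\Sigma_{n(\alpha)},\ 0\le s<T\},
$$
and let $\Omega_0\subset\Omega$ be the subset where $C=C_\alpha$. By Lemma
\ref{lemma: points},
\begin{equation} \label{equation: sizes}
  |\Omega_0|=|S|T,\qquad |\Omega|\ll Q^{2g+\epsilon}|S|T.
\end{equation}

The relation $P$ is used only through the following quotient. Let
$\overline R$ be $R_{J+k}$ modulo the span of the monomial multiples of
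$P$ that it contains. With $L=2(J+k)+1$, its dimension $d$ satisfies
\begin{equation} \label{equation: Hilbert}
  d\le L^g-(L-\deg P)^g\ll\kappa^{g-1}.
\end{equation}
Evaluation at $c$ factors through $\overline R$, so the class of $1$ is
nonzero. Choose a basis $m_1=1,m_2,\ldots,m_d$ of $\overline R$
consisting of monomials. By Cramer's rule and Hadamard's inequality, the
coordinates of all monomials of $R_{J+k}$ in this basis are rational
numbers with a common denominator, and the numerators and the
denominator are at most $\exp(O(\kappa^g))$ in absolute value.

Let $I$ be the family of all products $y\,u\,\theta^\mu$. Here $y$ is a
monomial of degree at most $aT$ in the coordinates of $X^\circ$, the
function $u$ is one of the products spanning $U_k$, and
$\theta^\mu\in R_J$. The constant $a$ is chosen in Lemma
\ref{lemma: independent} below. We have $|I|=Q^{O(1)}$. For $F\in I$ and
$\omega=(C,\alpha,s)\in\Omega$, the value
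$$
  (\partial^sF)(x_C,\be_C\delta(\theta)\gamma_\alpha;\theta)
$$
lies in $R_{J+k}$, since $\partial$ preserves $\O(X^\circ)\otimes U_k$.
Write its class in $\overline R$ as $\sum_i\xi_{\omega,i}(F)m_i$. This
defines vectors $\xi_{\omega,i}\in\Qb^I$. The group $\Gal(\Qb/E)$ permutes
them through its action on $C$. Let $W$ be the span of those with
$i\ge2$.

\begin{Lemma} \label{lemma: independent}
For a suitable constant $a$ and all large $Q$, the vectors
$\xi_{\omega,1}$, $\omega\in\Omega$, are linearly independent modulo $W$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lemma: points}, the points $x_C$ are distinct, and there
are $O(Q^{4g+\epsilon})$ of them. To $x_C$, with $C\in\Sigma_n$, attach
the horizontal frame through $\be_C$ and the $\kappa$-separated family of
the $\gamma_\alpha$ with $\alpha\in S$ and $n(\alpha)=n$. For large $Q$,
on each component of $X$ that contains such points, we have
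$$
  (\kappa^{2g}/|\Sigma|)^q\ge Q^{\epsilon q}=Q^{11g},\qquad
  r\le(2k+1)^{3g}(2J+1)^g\ll Q^{10g}.
$$
So Proposition \ref{proposition: interpolation} applies, with $\infty$
chosen outside $X^\circ$.

In our trivializations, the coefficients of a section of
$\cE_J(D\infty)$ are functions on $X^\circ$ with poles of order
$O(D+k)=O(T)$. For a suitable constant $a$, all these sections therefore
lie in the span of $I$. Prescribing the first $T$ Taylor coefficients
along a horizontal frame is the same as prescribing the derivatives
$\partial^s$ for $s<T$. Hence, for each $\omega$, there is a linear
combination of members of $I$ on which $\xi_{\omega,1}$ is $1$ and every
other $\xi_{\omega',i}$ is $0$.
\end{proof}

Let $E'$ be a finite Galois extension of $E$ containing the coordinates
of all the $(x_C,\be_C)$. For a place $v'$ of $E'$, use the absolute value
extending the usual one on $\Q$, and put
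$n_{v'}=[E'_{v'}:\Q_{v'}]/[E':\Q]$. We give $E'^I$ and its exterior powers
the maximum norm at finite places and the Euclidean norm at infinite
places.

\begin{Lemma} \label{lemma: row height}
For all $\omega$ and $i$, we have
$\sum_{v'}n_{v'}\log^+\|\xi_{\omega,i}\|_{v'}\ll T\log Q$.
\end{Lemma}

\begin{proof}
Fix generators of the coordinate ring of $X^\circ\times\GL_2^g$ that
include the coordinates of $X^\circ$, the matrix entries and the inverse
determinants. The derivation $\partial$ sends each of them to a fixed
polynomial in them. By Leibniz's rule, for $s<T$, every $\partial^s(yu)$
is a polynomial of degree $O(T)$ in these generators. The coefficients of
all these polynomials have a common denominator of size $\exp(O(T))$, and
their conjugates have size at most $\exp(O(T\log T))$.

We substitute $(x_C,\be_C\delta(\theta)\gamma_\alpha)$. The entries of
$\gamma_\alpha$ and the inverses of its determinants have height
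$O(\log Q)$, and so does $(x_C,\be_C)$ by Lemma \ref{lemma: height}. Hence
the coefficients of the resulting Laurent polynomials, for all $F\in I$
together, form a vector of height $O(T\log Q)$. Passing to the basis
$m_i$ adds $O(\kappa^g)=O(T)$. The use of Euclidean norms adds
$O(\log Q)$.
\end{proof}

For $\omega\in\Omega_0$, put
$\zeta_\omega=\sum_im_i(c)\xi_{\omega,i}\in\Qb_p^I$. Then
\begin{equation} \label{equation: congruence}
  \zeta_\omega\equiv\xi_{\omega,1}\pmod{W\otimes\Qb_p}.
\end{equation}

\begin{Lemma} \label{lemma: small}
Let $N=|\Omega_0|$. For the $p$-adic norm, we have
$$
  \log\Bigl\|\bigwedge_{\omega\in\Omega_0}\zeta_\omega\Bigr\|
  \le-\frac{N(N-1)}2\log p+O(NT).
$$
\end{Lemma}

\begin{proof}
For $F\in I$, put $\theta=c$ and restrict $F$ to the horizontal frame
$\bff$. This gives an element $\sum_jz_j(F)t^j$ of $E_v\langle t\rangle$.
It is a product of $O(T)$ elements of a fixed finite subset of that
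algebra. So the vectors $z_j\in E_v^I$ have norm at most $\exp(O(T))$,
uniformly in $j$.

Let $\omega=(C,\alpha,s)\in\Omega_0$. By Lemma \ref{lemma: leaf}, and since
$F$ is invariant under scalars,
$$
  \zeta_\omega=\sum_{j\ge0}(\partial^st^j)(x_C)\,z_j.
$$
On the disc, $\partial=h(t)\,d/dt$ with a fixed
$h\in E_v\langle t\rangle$. Thus $\partial^st^j$ has Gauss norm at most
$\|h\|^s$, and it is divisible by $t^{j-s}$ if $j\ge s$. As
$|t(x_C)|\le p^{-1}$, the $j$th term of the sum has norm at most
$\exp(O(T))p^{-j}$. Now expand the exterior product. A nonzero term
involves $N$ distinct indices $j$, whose sum is at least $N(N-1)/2$. The
ultrametric inequality gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main}]
Choose a basis $\xi_1,\ldots,\xi_l$ of $W$ among the $\xi_{\omega,i}$ with
$i\ge2$. Then $l+|\Omega|\le d|\Omega|$. By Lemma
\ref{lemma: independent},
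$$
  \Delta=\xi_1\wedge\cdots\wedge\xi_l\wedge
  \bigwedge_{\omega\in\Omega}\xi_{\omega,1}
$$
is nonzero. The product formula gives
$\sum_{v'}n_{v'}\log\|\Delta\|_{v'}\ge0$. Put
$$
  B_{v'}=\sum_{i=1}^l\log^+\|\xi_i\|_{v'}
  +\sum_{\omega\in\Omega}\log^+\|\xi_{\omega,1}\|_{v'}.
$$
By Hadamard's inequality, $\log\|\Delta\|_{v'}\le B_{v'}$ at every place.
By Lemma \ref{lemma: row height},
$\sum_{v'}n_{v'}B_{v'}\ll d|\Omega|T\log Q$.

Suppose that $v'$ lies above $v$. Then $|z|_{v'}=|\rho z|_p$ for some
$\rho\in\Gal(E'/E)$. The vectors $\rho\xi_1,\ldots,\rho\xi_l$ are again a
basis of $W$, and $\rho$ permutes the $\xi_{\omega,1}$. So
\eqref{equation: congruence} gives
$$
  \rho\Delta=\pm\rho\xi_1\wedge\cdots\wedge\rho\xi_l\wedge
  \bigwedge_{\omega\notin\Omega_0}\xi_{\omega,1}\wedge
  \bigwedge_{\omega\in\Omega_0}\zeta_\omega.
$$
By Lemma \ref{lemma: small},
$$
  \log\|\Delta\|_{v'}\le B_{v'}-\frac{N(N-1)}2\log p+O(NT).
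$$
The weights $n_{v'}$ of the places above $v$ add up to
$[E_v:\Q_p]/[E:\Q]$, which does not depend on $Q$. Summing over all
places, we obtain
$$
  N^2\ll d|\Omega|T\log Q.
$$
By \eqref{equation: sizes}, this says that
$|S|\ll dQ^{2g+\epsilon}\log Q$. With Lemma \ref{lemma: separated} and
\eqref{equation: Hilbert}, we get
$$
  Q^{4g-\epsilon}\ll Q^{(2+\epsilon)(g-1)+2g+\epsilon}\log Q
  =Q^{4g-2+g\epsilon}\log Q.
$$
Since $(g+1)\epsilon=1$, this means $Q\ll\log Q$, which is false for
large $Q$. Hence no relation $P$ exists.
\end{proof}
\end{section}

\begin{section}{Further examples}

\begin{Example}
Let $N$ be a Fermat prime and let $p\ne N$ be odd. Every nontrivial
subgroup of $(\Z/N)^\times$ contains $-1$, so Theorem
\ref{theorem: gamma} and \cite{GK} together cover all such $p$. The
numbers $\Gamma_p(a/N)$, $0<a<N/2$, are algebraic if $p\equiv1\pmod N$,
and are algebraically independent otherwise. For instance,
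$\Gamma_p(1/5)$ and $\Gamma_p(2/5)$ are algebraically independent for
every odd $p\equiv2,3,4\pmod5$.
\end{Example}

\begin{Example}
If $p\equiv11\pmod{12}$, then $\Gamma_p(1/3)$ and $\Gamma_p(1/4)$ are
algebraically independent, by part (2) of Theorem \ref{theorem: gamma}
with $d=-3,-4$. The $7$-adic formulas proposed in \cite{Yang} involve
$\omega_{d,7}$ for
$$
  d=-4,\ -43,\ -88,\ -120,\ -148,\ -163,\ -232,\ -312,\ -708.
$$
None of these is a square modulo $7$, so the nine numbers are
algebraically independent.
\end{Example}

\begin{Example} \label{example: ramified}
Let $p=3$, and let $A$ be an elliptic curve with complex multiplication
by $\Q(\sqrt{-3})$. It is stated in \cite[Section 7]{AF}, following
\cite[I.5.3]{Andre-book}, that the $3$-adic periods of $A$ are algebraic.
This is the reason for the ramification condition in the conjecture.
Theorem \ref{theorem: periods} gives transcendence degree $1$ instead, so
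we make the period explicit.

When $p$ divides the degree of the Fermat curve, Theorem
\ref{theorem: Coleman} must be replaced by \cite[Theorem 3.13]{Coleman}.
In the form \cite[Theorem 2.4(ii)]{Kashio}, it involves a continuous
extension of $\Gamma_p$ to $\Q_p\setminus\Z_p$, and not Morita's function.
For $w$ acting nontrivially on $\Q(\sqrt{-3})$, it shows that
$\beta_w(A,\sigma)$ is a nonzero rational power of
$\Gamma_3(2/3)/\Gamma_3(1/3)$. By the translation and duplication formulas
of the extended function, the cube of this quotient is an algebraic
multiple of $\xi^2$, where
$$
  \xi=\frac{\Gamma_3(5/6)}{\Gamma_3(1/3)}
     =\lim_{m\to\infty}\prod_{j=0}^{(3^m-1)/2}(1+3j)\in\Z_3.
$$
Thus the periods of $A$ are algebraic if and only if $\xi$ is. By Theorem
\ref{theorem: periods}, $\xi$ is transcendental.
\end{Example}
\end{section}

\end{document}
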